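\documentclass[11pt]{amsart}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\BC}{{\mathbb C}}
\newcommand{\BK}{{\mathbb K}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\BS}{{\mathbb S}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\CT}{{\mathcal T}}
\newcommand{\CZ}{{\mathcal Z}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hom}{\mathrm{Hom}}
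\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\Lim}{\mathrm{Lim}}
\newcommand{\pH}{{}^{p}\mathcal H}
\newcommand{\git}{/\!\!/}

\begin{document}
\title[Galois conjugation and motives of Higgs moduli]{Galois conjugation and the motives of \\ moduli spaces of Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complex projective variety of any dimension and let $G$ be a connected reductive group over $\BQ$. Automorphisms of the field $\BC$ act on the intersection cohomology of the $G$-character variety of $X$. We prove that non-abelian Hodge theory turns them into $\ell$-adic combinations of morphisms of Nori motives for the moduli space of Higgs bundles. Hence Galois conjugate components of the character variety, or of any cohomology jump locus, have the same Hitchin image, and their intersection cohomology groups carry isomorphic Dolbeault Hodge structures and isomorphic Galois representations. For $\mathrm{PGL}_n$ on a curve, this is the independence of the degree predicted by Hausel and Thaddeus.

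The proof combines a description of the Hitchin map at infinity by valuations with a support theorem for Hitchin maps in any dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Galois conjugation and Higgs bundles}\label{s0.1}
Let $X$ be a smooth connected complex projective variety of positive dimension, and let $G$ be a connected reductive group over $\BQ$. The character variety
\[
M_{\mathrm B}(X,G)=\Hom(\pi_1(X),G)\git G
\]
is an affine scheme over $\BQ$. By Simpson \cite{S1,S3}, its space of complex points is homeomorphic to the moduli space $M_{\mathrm{Dol}}(X,G)$ of semistable $G$-Higgs bundles with vanishing rational Chern classes. We write $M(X,G)$ for this topological space, and we speak of its Betti and Dolbeault algebraic structures. We fix a faithful representation $V$ of $G$ over $\BQ$, of dimension $n$. The characteristic polynomial of the Higgs field in $V$ defines the Hitchin map
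\[
h: M_{\mathrm{Dol}}(X,G)\to A_X:=\bigoplus_{i=1}^n H^0(X,\mathrm{Sym}^i\Omega_X^1),
\]
which is a projective morphism.

A subrepresentation $V_1\subset V$ and integers $i,j\geq 0$ determine a \emph{jump locus}
\begin{equation}\label{jump}
\big\{\rho \text{ semisimple}\ \big|\ \dim H^i(X,V_{1,\rho})\geq j\big\}\subset M(X,G).
\end{equation}
It is a closed subvariety for both structures. By a \emph{component} we mean an irreducible component of a jump locus. Taking $j=0$ gives the irreducible components of $M(X,G)$ itself.

An automorphism $\sigma$ of the field $\BC$ acts on representations by $\rho\mapsto\sigma\circ\rho$. It carries a component $Z$ to a component $Z^\sigma$. Through \'etale cohomology, it induces an isomorphism of intersection cohomology groups
\begin{equation}\label{sigma}
\sigma_*:\IH^*(Z,\BQ_\ell)\xrightarrow{\simeq}\IH^*(Z^\sigma,\BQ_\ell).
\end{equation}
This construction uses only the Betti structure. Unless $\sigma$ is the identity or complex conjugation, it is discontinuous and has no evident relation to harmonic metrics. On the Dolbeault side, $Z$ and $Z^\sigma$ are two families of Higgs bundles on the same variety $X$, with no visible algebraic correspondence between them.

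The basic example is $G=\mathrm{PGL}_n$ on a curve, where $\sigma$ permutes the components of degree coprime to $n$. For these components, de Cataldo, Maulik, Shen, and Zhang \cite{dCMSZ} showed that Galois conjugation respects the perverse filtration of the Hitchin map. Their argument identifies (\ref{sigma}) by its effect on Markman's tautological generators. No such generators are available for general $X$ and $G$. In this paper we show that Galois conjugation nevertheless always respects the Dolbeault structure on intersection cohomology, including its motive.

\subsection{Main results}
The Dolbeault structure makes $\IH^*(Z,\BQ)$ the Betti realization of a Nori motive over $\BC$, which we call the \emph{Dolbeault motive} of $Z$. Similarly, the perverse sheaves $\pH^k(Rh_*\IC_Z)$ underlie perverse Nori motives on $A_X$ in the sense of Ivorra--Morel \cite{IM}.

\begin{thm}\label{main}
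Let $Z$ be a component, let $\sigma\in\Aut(\BC)$, and let $\ell$ be a prime.
\begin{enumerate}
\item[(a)] The isomorphism (\ref{sigma}) is a $\BQ_\ell$-linear combination of morphisms of Dolbeault motives which preserve the perverse filtrations. In particular, $Z$ and $Z^\sigma$ have isomorphic Dolbeault motives with rational coefficients.
\item[(b)] We have $h(Z)=h(Z^\sigma)$, and for every $k$ there is an isomorphism of perverse Nori motives
\[
\pH^k(Rh_*\IC_Z)\simeq\pH^k(Rh_*\IC_{Z^\sigma}).
\]
\end{enumerate}
\end{thm}

The component $Z$ may be singular, it may consist of reducible representations, and its spectral varieties may be non-reduced. The following corollary does not mention motives.

\begin{cor}\label{cor1}
Let $Z$ be a component.
\begin{enumerate}
\item[(a)] Each $\sigma_*$ is a $\BQ_\ell$-linear combination of morphisms of Dolbeault Hodge structures. The groups $\IH^*(Z,\BQ)$ and $\IH^*(Z^\sigma,\BQ)$ are isomorphic as rational Hodge structures with perverse filtrations.
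\item[(b)] There is a finitely generated field $\mathbf k\subset\BC$, over which all the Dolbeault varieties $Z^\sigma$ are defined, such that every $\sigma_*$ commutes with the resulting action of $\mathrm{Gal}(\overline{\mathbf k}/\mathbf k)$.
\item[(c)] Assume that $Z$ is rationally smooth. After spreading out the Dolbeault varieties over a sufficiently large finitely generated subring of $\BC$, we have
\[
\#\big(Z\cap h^{-1}(a)\big)(\mathbb F_q)=\#\big(Z^\sigma\cap h^{-1}(a)\big)(\mathbb F_q)
\]
for every $\sigma$, every finite field $\mathbb F_q$, and every $\mathbb F_q$-point $a$ of the Hitchin base.
\end{enumerate}
\end{cor}

Thus $\IH^*(M(X,G),\BQ_\ell)$ carries two Galois actions, one from the coefficients of the local systems and one from a large enough field of definition of $X$, and these actions commute.

\subsection{Implications for degree independence}
Hausel and Thaddeus \cite{HT} expected the Hodge numbers of Higgs moduli spaces on a curve to be the same for all degrees coprime to the rank. This was proved by Groechenig--Wyss--Ziegler \cite{GWZ} using $p$-adic integration, and by Mellit \cite{Me} and Yu \cite{Yu} by counting points. It was refined to the level of sheaves by Kinjo--Koseki \cite{KK}, and to Voevodsky motives by Hoskins--Pepin Lehalleur \cite{HPL}. These results concern groups of type $A$ on curves. Theorem \ref{main} shows that degree independence is a case of a general property of Galois conjugation. For example, it gives the following.

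\begin{cor}\label{cor2}
Let $X$ be a curve and let $G$ be a complex semisimple group. If $d,d'\in\pi_1(G)$ generate the same subgroup, then the moduli spaces of semistable $G$-Higgs bundles of degrees $d$ and $d'$ have isomorphic Dolbeault motives, compatibly with the perverse filtrations.
\end{cor}

The fundamental group of an orbifold curve is that of a projective elliptic surface. So Theorem \ref{main} also applies to character varieties of punctured curves with local monodromies of finite order, for any $G$ and without a genericity assumption. There $\sigma$ raises all local monodromies to a common power prime to their orders, when $G$ is split.

In higher dimension the model is $G=\GL_1$. By Green--Lazarsfeld \cite{GL} and Simpson \cite{S2}, the components are then torsion translates of subtori, so conjugate components are translates of each other. In higher rank there are no translations, but Theorem \ref{main} says that their cohomological consequence persists.

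\begin{rmk}
We do not construct algebraic cycles inducing (\ref{sigma}), so we obtain no statement about Chow motives. We also make no claim about the ordinary cohomology of components which are not rationally smooth.
\end{rmk}

\subsection{Strategy and related work}
The proof has two independent parts.

In Sections \ref{sec2} and \ref{sec3}, we lift (\ref{sigma}) to an isomorphism of complexes over the Hitchin base. The reason this is possible is that, near infinity, the direction of $h(\rho)$ is determined by the growth rates of regular functions defined over $\BQ$. In rank two this principle goes back to Daskalopoulos--Dostoglou--Wentworth \cite{DDW}. For reductive groups, Huang and Su \cite[Theorem B(1)]{HS} recently recovered the normalized Hitchin map on the logarithmic boundary, in their proof of the geometric P=W conjecture. We include a short proof of the version that we need. It uses ultralimits as in \cite{Pa,KNPS} and estimates in the style of \cite{Mo,SS}.

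An isomorphism of constructible complexes need not be motivic. In Section \ref{sec4}, we prove that over each support the summands of $Rh_*\IC_Z$ are generated from a Tate motive by cup products with classes of degree one. This follows the pattern of Ng\^o's support theorem \cite{Ngo}, of its extension to intersection complexes \cite{MS1}, and of its versions for Lagrangian fibrations \cite{AF,dCKS}. Those results assume a group scheme action or a symplectic structure. We use instead circle actions given by twisting along spectral varieties, and a period argument shows that there are enough of them. In Section \ref{sec5} we conclude with the first Deligne splitting, as in \cite[Section 5.3]{dCMSZ}.

The invariance of the perverse filtration alone also follows from the P=W conjecture wherever that is known; see \cite{MS2,HMMS} for $\GL_n$ and \cite{Su} for reductive groups on punctured curves. That conjecture does not involve the Dolbeault Hodge structure. For the topology of conjugate character varieties of curves, see \cite{SZ}.

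\section{Components and their motives}\label{sec1}

\subsection{Components}\label{s1.1}
In either structure, $M(X,G)$ is a good quotient of a framed moduli space \cite{S3}. The jump locus (\ref{jump}) is the image of the closed invariant subset defined by the same inequality. On the Dolbeault side one uses the hypercohomology of the Dolbeault complex, which agrees with the cohomology of the local system by \cite[Lemma 2.2]{S1}. Hence jump loci are closed for both structures, defined over $\BQ$ on the Betti side, and stable under scaling of the Higgs field.

The irreducible components of a complex variety are the closures of the connected components of the locus where it is a topological manifold. Its intersection complex is also a topological invariant \cite{GM}. So neither the components $Z$ nor the complexes $\IC_Z$ depend on the choice of structure. We normalize $\IC_Z$ to be $\BQ[\dim Z]$ on the smooth locus.

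\subsection{Restriction to a curve}\label{s1.2}
Adding trivial summands to $V$ composes $h$ with a linear embedding. We may therefore assume that $V$ has a trivial summand and that $n\geq 3$.

Choose finitely many tangent vectors, at distinct points of $X$, such that evaluation on them is injective on $A_X$. Take a smooth complete intersection curve tangent to these vectors, and let $C$ be a ramified double cover of it, of genus $g\geq3$. Then $\pi_1(C)\to\pi_1(X)$ is surjective, and pullback embeds $A_X$ in
\[
A:=\bigoplus_{i=1}^nH^0(C,K_C^{i}).
\]
We put $M:=M(C,\GL_n)$. This is a normal irreducible variety in both structures \cite[II, Theorem 11.1]{S3}. Its Hitchin map $h:M\to A$ is surjective. Its general fiber is a torsor under the Jacobian of a smooth spectral curve, so all the fibers $M_a$ are connected.

Let $\eta\in H^2(M,\BQ)$ be the class of the theta line bundle. It is ample for the Dolbeault structure. On any family $E$ of semistable Higgs bundles, it pulls back to $-c_1(\det R\Gamma(C,E\otimes K_C^{1/2}))$.

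The restriction map $r:M(X,G)\to M$ is a morphism for both structures. On the Betti side it is defined over $\BQ$ and finite \cite[II, Section 9]{S3}. It is therefore proper with finite fibers, and hence also finite on the Dolbeault side. We set
\[
K_Z:=Rh_*r_*\IC_Z.
\]
This is $Rh_*\IC_Z$, viewed as a complex on $A$. It satisfies the decomposition theorem, and relative hard Lefschetz with respect to $\eta$. It is $\BC^*$-equivariant, so its global cohomology equals its stalk at $0$. The two descriptions bound the weights from opposite sides, so the Dolbeault Hodge structure on $\IH^m(Z,\BQ)$ is pure of weight $m$.

\subsection{Motivic maps}\label{s1.3}
From now on, motives and Hodge structures always refer to the Dolbeault structure. Let $\CG$ be the Tannaka group of Nori motives over $\BC$. A $\BQ_\ell$-linear map between realizations of motives is called \emph{motivic} if it commutes with $\CG_{\BQ_\ell}$. Equivalently, it is a $\BQ_\ell$-linear combination of morphisms of motives.

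The derived categories of perverse Nori motives have the six operations, compatibly with the Betti realization, which is exact and faithful on perverse objects \cite{IM,Te}. We use two formal consequences.
\begin{enumerate}
\item[(M1)] The perverse cohomology sheaves of $K_Z$, and their summands with a given strict support, are perverse motives. Restriction maps, cup products, and perverse filtrations are $\CG$-equivariant, both globally and on stalks.
\item[(M2)] Let $\CP,\CP'$ be perverse motives on $A$. The space $H^0(A,R\CH om(\CP,\CP'))$ of maps between the underlying perverse sheaves is a motive. Its $\CG$-invariants are the morphisms of perverse motives. Its evaluation maps on stalks and on global cohomology are $\CG$-equivariant.
\end{enumerate}
Both statements also hold for mixed Hodge modules. They hold as well for $\ell$-adic sheaves over a finitely generated field of definition $\mathbf k$, with $\mathrm{Gal}(\overline{\mathbf k}/\mathbf k)$ in place of $\CG$.

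\section{The Hitchin map at infinity}\label{sec2}

We write $t\cdot a=(t^ia_i)_i$ for the scaling action on $A$, and we put $\|a\|=\max_i|a_i|^{1/i}$ for fixed norms on the summands. Let $\BS:=(A\setminus0)/\BR_{>0}$, equipped with a metric, and let $\overline h:M\setminus M_0\to\BS$ be induced by $h$. The aim of this section is Proposition \ref{compact}.

\subsection{Harmonic norms}
Let $\BK$ be a field of characteristic $0$ with a non-archimedean absolute value, and let $E$ be an $n$-dimensional $\BK$-vector space. A norm on $E$ is \emph{diagonal} if $|\sum c_ie_i|=\max|c_i||e_i|$ for some basis $(e_i)$. The distance between two norms is $\sup_{v\neq0}\big|\log(|v|/|v|')\big|$. For diagonal norms it can be read off from the change of basis matrix. It follows that diagonal norms extend canonically to exterior powers and to valued extensions of $\BK$, and that these operations multiply distances by at most $n$.

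Let $\rho:\pi_1(C)\to\GL(E)$ be a representation and let $\widetilde C$ be the universal cover of $C$. A \emph{harmonic norm} on $\rho$ is a family of norms $|\cdot|_x$ on $E$, defined for $x\in\widetilde C$ outside the preimage of a finite subset of $C$, with the following properties.
\begin{enumerate}
\item[(i)] $|\rho(\gamma)v|_{\gamma x}=|v|_x$ for $\gamma\in\pi_1(C)$.
\item[(ii)] The family is bounded when $x$ stays in a compact subset of $\widetilde C$.
\item[(iii)] Around each point where the family is defined, there are a disc, a basis $(e_i)$, and harmonic functions $\varphi_i$ on the disc such that
\[
\Big|\sum c_ie_i\Big|_x=\max_i|c_i|e^{\varphi_i(x)}.
\]
\end{enumerate}
Its \emph{spectrum} is the multiset of local holomorphic $1$-forms $-\partial\varphi_i$.

To see that the spectrum is well defined, take $x,x'$ in the disc. The sum of the $m$ largest elements of the multiset
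\begin{equation}\label{multiset}
\{\varphi_i(x')-\varphi_i(x)\}_i
\end{equation}
is the logarithm of the norm of the identity map $(\wedge^mE,|\cdot|_x)\to(\wedge^mE,|\cdot|_{x'})$. So (\ref{multiset}) depends only on these two norms, and it depends on them continuously. Since the $\varphi_i$ are real analytic, the multisets (\ref{multiset}) for varying $x'$ determine the spectrum.

\begin{lem}\label{sub}
A harmonic norm induces harmonic norms on any subrepresentation $E'\subset E$ and on $E/E'$. On each disc as in (iii), their functions $\varphi_i$ form a partition of those of $E$.
\end{lem}

\begin{proof}
Let $w$ generate $\det E'$, and put $u(x)=\log|w|_x$. On a disc as in (iii) we have
\[
u=\max_I\Big(\log|w_I|+\sum_{i\in I}\varphi_i\Big),
\]
where the $w_I$ are the Pl\"ucker coordinates. So $u$ is subharmonic, and by (ii) it extends to a subharmonic function on $\widetilde C$. Deck transformations change $u$ by constants. Thus $dd^cu$ descends to an exact positive current on $C$, which must vanish. Hence $u$ is harmonic.

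By the minimum principle, an index $I$ attaining the maximum at one point of the disc attains it everywhere. Then $E'$ has a basis $e_i'=e_i+\sum_{j\notin I}c_{ij}e_j$, $i\in I$, with $|c_{ij}|e^{\varphi_j}\leq e^{\varphi_i}$ on the whole disc. Replacing $e_i$ by $e_i'$ for $i\in I$ therefore preserves the formula in (iii). This proves the lemma.
\end{proof}

\begin{lem}\label{trace}
Harmonic norms on two representations with the same traces have the same spectrum.
\end{lem}

\begin{proof}
The two representations have the same Jordan--H\"older factors. By Lemma \ref{sub}, it suffices to compare two harmonic norms $|\cdot|$ and $|\cdot|'$ on one representation $E$. For $s\in\BR$, the family $\max(|\cdot|,e^s|\cdot|')$ is the restriction of a harmonic norm on $E\oplus E$ to the diagonal. By Lemma \ref{sub}, it is harmonic, and for fixed nearby points $x,x'$ its multiset (\ref{multiset}) takes only finitely many values as $s$ varies. This multiset is continuous in $s$, so it is constant. For $s\ll0$ it is that of $|\cdot|$, and for $s\gg0$ it is that of $|\cdot|'$.
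\end{proof}

\subsection{Limits of harmonic bundles}
A point $\rho\in M$ is represented by a harmonic bundle with flat connection $\nabla=D+\theta+\theta^*$, where $D$ is the Chern connection. We use Simpson's estimate in the form
\begin{equation}\label{simpson}
\sup_C|\theta|\leq c\,(1+\|h(\rho)\|);
\end{equation}
see \cite[Proposition 2.1]{Mo}. Here and below, $c$ and $\epsilon$ denote positive constants independent of the bundle.

Let $\rho_k\in M$ and $R_k\to\infty$ satisfy $R_k^{-1}\cdot h(\rho_k)\to a\in A$. Fix a non-principal ultrafilter $\omega$. On the ring of complex sequences with $|z_k|\leq e^{O(R_k)}$, put $|z|=\lim_\omega|z_k|^{1/R_k}$. The quotient by the ideal $\{|z|=0\}$ is a non-archimedean valued field $\BK$.

Identify the flat sections of $\rho_k$ on $\widetilde C$ with $\BC^n$, using a basis which is orthonormal at a base point. A nonzero flat section satisfies
\begin{equation}\label{dlog}
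d\log|v|=-2\,\mathrm{Re}\,\frac{\langle\theta v,v\rangle}{|v|^2},
\end{equation}
which is $O(R_k)$ by (\ref{simpson}). So the $\rho_k$ define a representation on $\BK^n$, and the norms $|v|_x=\lim_\omega|v_k(x)|^{1/R_k}$ satisfy (i) and (ii).

\begin{prop}\label{limit}
These norms form a harmonic norm, whose spectrum is the multiset of eigenvalues determined by $a$.
\end{prop}

\begin{proof}
We omit the index $k$. Remove the finitely many points of $C$ where the number of distinct eigenvalues of $a$ drops. On a disc around any other point $x_0$, write these distinct eigenvalues as $\lambda_i(z)dz$, and write $\theta=f\,dz$. For large $k$ the eigenvalues of $f/R$ form clusters near the $\lambda_i$. Let $p_i$ be the corresponding holomorphic spectral projectors. At each point, $p_i$ is a polynomial in $f/R$ of degree less than $n$ with bounded coefficients.

For a holomorphic endomorphism $s$ commuting with $f$, Hitchin's equation gives
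\begin{equation}\label{bochner}
\partial_z\partial_{\bar z}|s|^2=|D_zs|^2+|[f^*,s]|^2 .
\end{equation}
We first apply this to $p=p_i$. The function $u=|p|^2-\mathrm{rank}(p)=\frac12|p-p^*|^2$ is bounded. We have
\[
|p-p^*|\leq|[p^*,p]|\leq cR^{-1}|[f^*,p]|.
\]
The first inequality holds for every projector, and the second holds because $p^*$ is a polynomial in $f^*/R$. Therefore $\partial_z\partial_{\bar z}u\geq\epsilon R^2u$. By the maximum principle, $u$ is exponentially small in $R$ on a smaller disc. Hence $\nabla^{0,1}p=[\theta^*,p-p^*]$ is exponentially small in the supremum norm. Integrating (\ref{bochner}) against a cutoff function shows that $\nabla p=Dp+[\theta^*,p]$ is exponentially small in $L^2$, after shrinking the disc again.

On the disc of radius $\delta$ around $x_0$, parallel transport distorts the metric by at most $e^{c\delta R}$. For small $\delta$, both estimates therefore remain valid in a flat frame which is orthonormal at $x_0$. In this frame, the Poincar\'e inequality and the Cauchy--Pompeiu formula show that $p(x)-p(x_0)$ is exponentially small on the disc of radius $\delta/2$. For small $\delta$ the same is true in the metric at $x$. Let $E_i$ be the space of flat sections whose value at $x_0$ lies in the image of $p_i(x_0)$. We conclude that, at every point $x$ of this disc and up to errors tending to $0$, the $E_i$ are mutually orthogonal and agree with the images of the $p_i(x)$.

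Next we apply (\ref{bochner}) to $s=f$. Integrating against a cutoff function gives $\|[f^*,f]\|_{L^2}=O(R)$. So the bounded endomorphisms $f/R$ are asymptotically normal in measure. Since normal matrices are semisimple, $f/R-\sum\lambda_ip_i$ tends to $0$ in measure. Put $\varphi_i(x)=-2\,\mathrm{Re}\int_{x_0}^x\lambda_i\,dz$. For $0\neq v\in E_i$, consider the functions
\[
R^{-1}\log\frac{|v(x)|}{|v(x_0)|}-\varphi_i(x).
\]
By (\ref{dlog}), their gradients are bounded and tend to $0$ in measure, uniformly in $v$. They vanish at $x_0$, so they tend to $0$ uniformly. Bases of the $E_i$ which are orthonormal at $x_0$ now give a basis of $\BK^n$ satisfying (iii), with $-\partial\varphi_i=\lambda_i\,dz$.
\end{proof}

\subsection{Compactifications over $\BQ$}
Enumerate the countable ring $\BQ[M_{\mathrm B}]$ as $f_1,f_2,\dots$, in such a way that $f_1,\dots,f_b$ generate it. Put
\[
R(\rho)=\max_{i\leq b}\log^+|f_i(\rho)|,\qquad t_i(\rho)=\frac{\log^+|f_i(\rho)|}{R(\rho)} .
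\]
Each $t_i$ is bounded on the set $\{R\geq1\}$. We also have
\begin{equation}\label{compare}
c^{-1}(1+R(\rho))\leq1+\|h(\rho)\|\leq c\,(1+R(\rho)).
\end{equation}
The first inequality follows from (\ref{simpson}) and (\ref{dlog}). For the second, conjugate $\rho$ so as to minimize $\sum|\rho(\gamma)|^2$ over a finite symmetric generating set. By Kempf--Ness, such minimal tuples of matrices form a closed cone meeting the null cone only at $0$. Their norms are thus bounded polynomially in terms of finitely many invariants, so $\log|\rho(\gamma)|=O(1+R(\rho))$. Geodesic interpolation gives an equivariant map to $\GL_n(\BC)/\mathrm U(n)$ with Lipschitz constant $O(1+R(\rho))$. Since the harmonic metric minimizes energy, we get $\|h(\rho)\|^2\leq c\int_C|\theta|^2=O((1+R(\rho))^2)$.

\begin{lem}\label{uniform}
For every $\varepsilon>0$ there is an integer $N$ with the following property. If $R(\rho),R(\rho')\geq N$ and $|t_i(\rho)-t_i(\rho')|\leq1/N$ for all $i\leq N$, then $\overline h(\rho)$ and $\overline h(\rho')$ are at distance at most $\varepsilon$.
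\end{lem}

\begin{proof}
Otherwise there are counterexamples $(\rho_k,\rho_k')$ with $N=k\to\infty$. Put $R_k=R(\rho_k)$ and $R_k'=R(\rho_k')$. By (\ref{compare}), we may assume that $R_k^{-1}\cdot h(\rho_k)$ and $R_k'^{-1}\cdot h(\rho_k')$ converge to nonzero limits $a\neq a'$. We obtain representations over valued fields $\BK$ and $\BK'$, and hence multiplicative seminorms $|\cdot|$ and $|\cdot|'$ on $\BQ[M_{\mathrm B}]$.

By assumption, $\max(1,|f|)=\max(1,|f|')$ for all $f$. Some generator $f_i$ has $|f_i|=|f_i|'>1$. Applying the equality to $ff_i^m$ for large $m$ shows that the two seminorms coincide. So $\BK$ and $\BK'$ are extensions of one valued field, the residue field of this seminorm. Two valued extensions of a valued field embed over it into a common one. Over that field the two representations have the same traces. Proposition \ref{limit} and Lemma \ref{trace} give $a=a'$, a contradiction.
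\end{proof}

Let $\overline M$ be a compactification of $M_{\mathrm B}$, and let $Y$ be a closed subscheme of its boundary. We denote by $\Lim(Y)\subset\BS$ the set of limits of $\overline h(\rho_k)$, for sequences $\rho_k\in M$ converging to a point of $Y(\BC)$.

\begin{prop}\label{compact}
For every $\varepsilon>0$, there is a projective compactification $\overline M$ of $M_{\mathrm B}$ over $\BQ$ whose boundary is covered by finitely many closed subschemes $D_m$, defined over $\BQ$, such that each $\Lim(D_m)$ has diameter at most $\varepsilon$.
\end{prop}

\begin{proof}
Take $N$ as in Lemma \ref{uniform} and put $q=2N$. Let $T$ be an integer bounding $t_1,\dots,t_N$ on $\{R\geq1\}$. For $i\leq N$ and $0\leq p\leq qT+1$, consider the morphism
\[
\mu_{i,p}=[f_i^q:1:f_1^p:\dots:f_b^p]:M_{\mathrm B}\to\BP^{b+1}.
\]
Let $\overline M$ be the closure of $M_{\mathrm B}$ in the product of $\BP^b$ and all these projective spaces. The largest absolute value among the last $b+1$ coordinates is $e^{pR}$. So if the first coordinate of $\mu_{i,p}$ vanishes at a boundary point, then $t_i\leq p/q$ near that point. If all the other coordinates vanish there, then $t_i\geq p/q$ near it.

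For an integer vector $m\in[0,qT]^N$, define $D_m$ inside the boundary by the following closed conditions, for all $i\leq N$. The first coordinate of $\mu_{i,m_i+1}$ vanishes, and if $m_i\geq1$, then all but the first coordinate of $\mu_{i,m_i-1}$ vanish. Near $D_m$ we have $|t_i-m_i/q|\leq1/q$, so Lemma \ref{uniform} bounds the diameter of $\Lim(D_m)$.

Finally, approach a boundary point by a sequence along which each $t_i$ converges, and let $m_i$ be an integer nearest to $q\lim t_i$. Since $R\to\infty$, the point lies in $D_m$.
\end{proof}

\section{Galois conjugation over the Hitchin base}\label{sec3}

We fix $\sigma$ and a component $Z$. In this section all coefficients are $\BQ_\ell$, and complexes on $A$ are taken in the classical topology.

\subsection{Lifting to complexes}

\begin{thm}\label{lift}
There are isomorphisms
\[
\Phi:Rh_*\BQ_{\ell,M}\xrightarrow{\simeq}Rh_*\BQ_{\ell,M},\qquad\Phi:K_Z\xrightarrow{\simeq}K_{Z^\sigma}
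\]
which induce $\sigma_*$ on global cohomology. For $a\in A$, $\alpha\in H^*(M_a)$, and $x$ in the stalk cohomology of either complex at $a$, they satisfy $\Phi(\alpha\cup x)=\Phi(\alpha)\cup\Phi(x)$.
\end{thm}

\begin{proof}
Let $(\CF,\CF')$ be either $(\BQ_\ell,\BQ_\ell)$ or $(r_*\IC_Z,r_*\IC_{Z^\sigma})$. In both cases $\sigma$ carries $\CF$ to $\CF'$, as \'etale complexes on $M_{\mathrm B}\otimes\BC$. Their direct images on $A$ are $\BC^*$-equivariant. Triangulate $\BS$ so that the cohomology sheaves of all these direct images are locally constant on the cone over each open simplex. Let $x_v$ be the barycentric coordinates. For a simplex $\tau$, put
\[
U_\tau(\kappa,t)=\{a\in A\ |\ \|a\|>t,\ \ x_v(a)>\kappa\ \text{ for all }v\in\tau\}.
\]
We let the empty simplex stand for the origin, and we put $U_\emptyset(\kappa,t)=A$.

Let $K$ be one of the direct images. For $0\leq\kappa<1/\dim_\BR A$ and $t\geq 0$, the complex $R\Gamma(U_\tau(\kappa,t),K)$ computes the stalk of $K$ along the cone over $\tau$. Consequently $K$ is recovered from the diagram $\tau\mapsto R\Gamma(U_\tau(0,0),K)$, by pullback along the map from $A$ to the poset of simplices (cf.\ \cite[Section 8.1]{KS}). It suffices to construct $\Phi$ in the derived category of such diagrams.

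Fix $\kappa>0$ with $2\kappa<1/\dim_\BR A$. By Proposition \ref{compact}, choose $j:M_{\mathrm B}\hookrightarrow\overline M$ so that every $x_v$ varies by less than $\kappa$ on every $\Lim(D_m)$. For $i=1,2$, let $Y_v^i$ be the union of those $D_m$ with
\[
\Lim(D_m)\subset\{x_v>(i-1)\kappa\}.
\]
Put $Y_\tau^i=\bigcap_{v\in\tau}Y_v^i$ and $Y^i_\emptyset=\overline M$. These are closed subschemes over $\BQ$, with $Y^2_\tau\subset Y^1_\tau$. They have two properties.
\begin{enumerate}
\item[(1)] For every $t$, the set $h^{-1}U_\tau((i-1)\kappa,t)$ contains the intersection of $M$ with a neighborhood of $Y_\tau^i(\BC)$.
\item[(2)] Every neighborhood of $Y_\tau^i(\BC)$ contains $h^{-1}U_\tau(i\kappa,t)$ for large $t$.
\end{enumerate}
Property (1) follows from the definition of $\Lim$ and the properness of $h$. For (2), suppose that a sequence satisfying $x_v>i\kappa$ for all $v\in\tau$ converges to a point of $D_m$. Then $\Lim(D_m)$ meets each set $\{x_v\geq i\kappa\}$, so $D_m\subset Y^i_\tau$. Compactness of $\overline M(\BC)$ now gives (2).

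Consider the diagrams
\[
K^i_\tau(\CF)=\varinjlim_tR\Gamma(h^{-1}U_\tau(i\kappa,t),\CF),\qquad\Psi^i_\tau(\CF)=R\Gamma(Y^i_\tau(\BC),Rj_*\CF).
\]
Cohomology of a compact set is the direct limit over its neighborhoods. Using one flabby resolution of $\CF$, we therefore obtain from (1) and (2) restriction maps of diagrams
\begin{equation}\label{chain}
K^0(\CF)\to\Psi^1(\CF)\to K^1(\CF)\to\Psi^2(\CF)\to K^2(\CF).
\end{equation}
The three diagrams $K^i(\CF)$ represent $Rh_*\CF$, and the maps between them are quasi-isomorphisms.

The diagrams $\Psi^i$, and the map $\Psi^1\to\Psi^2$, are built from morphisms of $\BQ$-schemes. Artin's comparison and the action of $\sigma$ both come from morphisms of sites, so they apply to diagrams. They give isomorphisms $\Psi^i(\CF)\simeq\Psi^i(\CF')$ commuting with $\Psi^1\to\Psi^2$. We define $\Phi$ as the composition
\[
K^0(\CF)\to\Psi^1(\CF)\simeq\Psi^1(\CF')\to K^1(\CF').
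\]
Composing further with $K^1(\CF')\to\Psi^2(\CF')\simeq\Psi^2(\CF)\to K^2(\CF)$ gives the quasi-isomorphism (\ref{chain}). So $\Phi$ is injective on stalk cohomology. The same argument for $\sigma^{-1}$ shows that the stalks have equal dimensions, so $\Phi$ is an isomorphism. For $\tau=\emptyset$ it is $\sigma_*$. Finally, every map used in its definition respects cup products.
\end{proof}

\subsection{Classes of degree one}
The Jacobian $\Jac(C)$ acts on $M$ over $A$ by tensor product. Define an endomorphism $e$ of $R^1h_*\BQ_\ell$ by the composition
\[
H^1(M_a)\to H^1(\Jac(C))\xrightarrow{\ \frac1n\det^*\ }H^1(M_a),
\]
where the first map is pullback to an orbit. It is a projector, and it is motivic on each stalk.

Let $A^\circ\subset A$ be the locus where the spectral curve $\Sigma_a\subset T^*C$ is smooth. Over $A^\circ$, the projector $e$ gives the decomposition $H^1(M_a)=H^1(C)\oplus H_{\mathrm{Prym}}$. The monodromy of $H_{\mathrm{Prym}}$ is generated by the Picard--Lefschetz transformations in a single orbit of vanishing cycles, which span it \cite{Ba}. In particular, $H_{\mathrm{Prym}}$ is absolutely irreducible and non-constant.

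\begin{prop}\label{H1}
There are $c_1,c_2\in\BQ_\ell^*$ such that $\Phi=c_1e+c_2(1-e)$ on $R^1h_*\BQ_\ell$. In particular, $\Phi$ is motivic on $H^1(M_a)$ for every $a\in A$.
\end{prop}

\begin{proof}
The image of $e$ is pulled back from $H^1$ of the split torus $M_{\mathrm B}(C,\GL_1)$, on which $\sigma$ acts by a scalar. By Schur's lemma, $\Phi$ preserves $H_{\mathrm{Prym}}$ and acts on it by a scalar. This proves the formula over $A^\circ$.

It remains to show the following: if $B\subset A$ is a ball and $\xi\in H^1(h^{-1}B)$ vanishes on the fibers over $B^\circ=B\cap A^\circ$, then $\xi=0$. Over $B^\circ$, the class $\xi$ is the pullback of some $\xi_0\in H^1(B^\circ)$. The group $H_1(B^\circ)$ is generated by boundaries of small discs transverse to the discriminant. Since $h$ is proper and surjective, each such disc lifts to $M$ after a ramified base change. So $\xi_0$ vanishes on a multiple of each boundary, and $\xi_0=0$. As $M$ is normal, $\pi_1(h^{-1}B^\circ)\to\pi_1(h^{-1}B)$ is surjective. Hence $\xi=0$.
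\end{proof}

\subsection{The theta class}

\begin{prop}\label{H2}
The class $\sigma_*\eta\in H^2(M)$ acts on $\IH^*(Z^\sigma)$ as a $\BQ_\ell$-linear combination of Dolbeault divisor classes.
\end{prop}

\begin{proof}
Let $a\in A^\circ$. The restriction of $\eta$ to $M_a$ is monodromy invariant, so it lies in $\wedge^2H^1(C)\oplus\wedge^2H_{\mathrm{Prym}}$. Its first component is the restriction of the divisor class $\eta_C=n^{-2}\det^*\eta_J$, where $\eta_J$ is the pullback of $\eta$ to an orbit of $\Jac(C)$. By Theorem \ref{lift} and Proposition \ref{H1}, the class
\[
\xi=\sigma_*\eta-c_2^2\,\eta-(c_1^2-c_2^2)\,\eta_C
\]
vanishes on $M_a$. We show that it acts by zero.

Let $M^s\subset M$ be the stable locus, and let $N^s$ be the moduli space of stable bundles of rank $n$ and degree $0$. Since $g\geq3$, the complement of $T^*N^s$ in $M$ has codimension at least two \cite[Theorem II.6]{Fa}. So does the non-stable locus in the stack of bundles. The cohomology of that stack \cite{AB} then gives $b_2(M^s)=b_2(N^s)=\binom{2g}{2}+1$. The class $\eta$ and the subspace $\det^*H^2(\Jac(C))$ span a space of this dimension on $M_a$, because $\eta$ is ample. So $H^2(M^s)\to H^2(M_a)$ is injective, and $\xi$ vanishes on $M^s$.

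Now consider any rational class in $H^2(M)$ which vanishes on $M^s$. Pull it back to a resolution which is an isomorphism over $M^s$. The result is a combination of exceptional divisors with degree zero on all contracted curves. It vanishes by the negativity lemma. By \cite[Proposition 8.2.5]{D1}, the restriction of the class to the projective variety $M_0$ lies in $W_1H^2(M_0)$. Since $H^2(M)=H^2(M_0)$ as mixed Hodge structures, we conclude that $\xi\in W_1H^2(M)$. The purity of $\IH^*(Z^\sigma)$ forces $\xi$ to act by zero.
\end{proof}

\section{A support theorem}\label{sec4}

In this section coefficients are rational. We fix a component $Z$ and write $N=\dim Z$, $K=K_Z$, and $Z_a=Z\cap h^{-1}(a)$.

\subsection{Statement}\label{s4.1}
By the decomposition theorem,
\[
K\simeq\bigoplus_k\pH^k(K)[-k],\qquad\pH^k(K)=\bigoplus_S\IC(S,L^k_S),
\]
where $S$ runs over finitely many irreducible closed subvarieties of $A_X$. Fix one of them, of dimension $s$, and a general point $a\in S$. Let $L^k$ be the fiber of $L^k_S$ at $a$. It is a direct summand of
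\[
\CH^{-s}(\pH^k(K))_a=\Gr^P_kH^{k-s}(K_a).
\]

Let $B\subset A$ be a small ball around $a$. A morphism $K|_B\to K|_B[\pm1]$ induces maps on perverse cohomology. These preserve strict supports, so they give maps $L^k\to L^{k\pm1}$. Every class in $H^1(M_a)$ extends to $h^{-1}(B)$ for small $B$. Thus cup product induces
\begin{equation}\label{cup}
H^1(M_a)\otimes L^k\to L^{k+1},
\end{equation}
which is a morphism of motives by (M1).

\begin{thm}\label{support}
Let $a\in S$ be a general point.
\begin{enumerate}
\item[(a)] We have $L^k=0$ for $|k|>s$, and $L^{-s}$ is a direct sum of copies of the Tate motive $\BQ(s-N/2)$.
\item[(b)] If $a$ is as in Lemma \ref{period} below, then (\ref{cup}) is surjective for all $k\geq-s$.
\end{enumerate}
\end{thm}

\subsection{Proof of Theorem \ref{support} (a)}
Let $Y\subset Z$ be a closed subvariety for both algebraic structures. We claim that
\begin{equation}\label{half}
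2\dim(Y\cap Z_a)\leq\dim Y .
\end{equation}
Indeed, an irreducible subvariety of $Y\cap Z_a$ of dimension $d$ is projective. It pairs non-trivially with $\eta^d$, so $H_{2d}(Y)\neq0$. Since $Y$ is affine in the Betti structure, this forces $2d\leq\dim Y$.

Let $Y_m$ be the closure of the support of $\CH^{-m}(\IC_Z)$. By Section \ref{s1.1}, it is a subvariety for both structures. We have $Y_N=Z$, and $\dim Y_m<m$ for $m<N$. By (\ref{half}), $H^p(Z_a,\CH^{-m}(\IC_Z))=0$ for $p>\dim Y_m$. The hypercohomology spectral sequence gives $H^i(K_a)=0$ for $i>0$. It also gives a surjection
\[
H^N(\nu^{-1}Z_a)=H^N(Z_a,\CH^{-N}(\IC_Z))\to H^0(K_a),
\]
where $\nu$ is the Dolbeault normalization of $Z$. This surjection is induced by $\nu_*\BQ[N]\to\IC_Z$, so it is a morphism of motives. Its source is a sum of copies of $\BQ(-N/2)$, since $\nu^{-1}Z_a$ is projective of dimension at most $N/2$.

Hence $L^k=0$ for $k>s$, and $L^s$ is a sum of copies of $\BQ(-N/2)$. We conclude by relative hard Lefschetz, which gives $L^{-k}\simeq L^k(k)$. \qed

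\subsection{Twisting}\label{s4.3}
Choose a maximal torus of $G_\BC$ and a weight basis of $V_\BC$. The Lie algebra of the torus becomes a subspace $\ft\subset\BC^n$ defined over $\BQ$. Let $(P,\theta)$ be a $G$-Higgs bundle and let $x\in X$. The components of $\theta_x$ commute, so their semisimple parts are simultaneously conjugate to an element
\[
y=(y_1,\dots,y_n)\in\ft\otimes T_x^*X\subset(T_x^*X)^n .
\]
The Weyl group orbit of $y$ is determined by the values of the $G$-invariant polynomials on $\theta_x$. It depends continuously on $x$ and on the point of $M(X,G)$.

Let $F$ be a connected component of the fiber of $M(X,G)$ over $a$. Since $F$ is projective, the invariant polynomials are constant on it. So the orbits above form a variety $\widetilde X\subset\ft\otimes T^*X$, finite over $X$, which is the same for all points of $F$. The coordinates $y_i$ of its points sweep out the spectral variety $\Sigma\subset T^*X$.

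We define a sheaf $\CZ$ on $X$. Its sections over an open set $O$ are the locally constant functions $u:\Sigma|_O\to\BQ$ such that
\begin{equation}\label{admissible}
(u(y_1),\dots,u(y_n))\in\ft\quad\text{for all }y\in\widetilde X|_O .
\end{equation}
A class in $H^1(X,\CZ)$ has an image in $H^1(\Sigma,\BQ)$, which we denote by the same letter. For a ball $B$ around $a$, let $\CT$ be the connected component containing $F$ of the preimage of $B$ in $M(X,G)$.

\begin{lem}\label{twist}
Let $v_1,\dots,v_m\in H^1(X,\CZ)$. After multiplying them by a positive integer and shrinking $B$, there is a continuous action of $(\BC^*)^m$ on $\CT$ over $B$ which preserves $Z\cap\CT$. View the Higgs bundle $P(V)$ as a sheaf on $T^*X$. Then $(t_i)$ acts on it by tensoring with the flat line bundle, defined near $\Sigma$, with monodromy $\prod t_i^{v_i}$.
\end{lem}

\begin{proof}
Represent a class $v$ by a \v{C}ech cocycle $(u_{\alpha\beta})$ on a finite cover. After shrinking the cover, each $u_{\alpha\beta}$ takes finitely many values, and we scale so that these are integers. The cocycle then extends, as a cocycle of locally constant functions, to a neighborhood of $\Sigma$ in $T^*X$. Condition (\ref{admissible}) persists for $y$ in a neighborhood of $\widetilde X$. By properness, if $B$ is small, then the orbits attached to every Higgs bundle $(P,\theta)$ in $\CT$ lie in this neighborhood.

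Let $u_{\alpha\beta}(\theta)$ be the endomorphism of $P(V)$ which acts by $u_{\alpha\beta}(y_i)$ on the generalized eigenspace of $y_i$. It commutes with $\theta$, and it is holomorphic, also in families. By (\ref{admissible}), it is a section of $\mathrm{ad}(P)$. So for $t\in\BC^*$, the elements $t^{u_{\alpha\beta}(\theta)}$ form a cocycle of automorphisms of $(P,\theta)$. Regluing by this cocycle gives a new $G$-Higgs bundle, whose spectral sheaf is the stated tensor product. The constructions for different $t$ and $v$ commute, and they are multiplicative in $t$.

Regluing preserves the characteristic polynomial. It gives a bijection between the Higgs subsheaves of the two associated vector bundles. Chern classes and Hilbert polynomials are constant in $t$, so semistability is preserved. We get a holomorphic $G$-invariant map from the product of $(\BC^*)^m$ with the framed moduli space over $\CT$ to $M(X,G)$. It descends to a continuous action on $\CT$.

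Since $V$ has a trivial summand, $\Sigma$ contains the zero section, and (\ref{admissible}) forces $u_{\alpha\beta}$ to vanish there. So the line bundle is trivial near the zero section. The Dolbeault complex of $P(V_1)$ is the direct image of a Koszul complex on $T^*X$ which is exact off the zero section. Its hypercohomology is therefore unchanged, and the action preserves the jump loci. As the group is connected, it preserves $Z\cap\CT$, by the topological description of components in Section \ref{s1.1}.
\end{proof}

\subsection{Periods}
We now show that $H^1(X,\CZ)$ is large. Let $Y$ be a projective subvariety of a complex manifold, and let $\lambda$ be a holomorphic $1$-form on that manifold. A continuous function $\phi$ on an open subset of $Y$ is a \emph{primitive} of $\lambda$ if $d(\phi\circ\gamma)=\gamma^*\lambda$ for every holomorphic disc $\gamma$ in that subset. Primitives are compatible with pullback.

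\begin{lem}\label{primitive}
At every point $p\in Y$ there is a unique germ of a primitive vanishing at $p$.
\end{lem}

\begin{proof}
A continuous function on an analytic space which is constant along all holomorphic discs is locally constant, as one sees on a resolution. This gives uniqueness.

Let $q:Y'\to Y$ be a projective resolution. The holomorphic form $q^*\lambda$ is closed. Its local primitives are locally constant on $q^{-1}(p)$, so those which vanish there glue to a function $\phi'$ near $q^{-1}(p)$. The difference of the two pullbacks of $\phi'$ to $Y'\times_YY'$ is constant along discs, and it vanishes over $p$. By properness it vanishes over a neighborhood of $p$. Hence $\phi'$ descends to a continuous function on $Y$ near $p$. This is a primitive, because discs lift locally to $Y'$ after a ramified base change.
\end{proof}

From now on, $\lambda$ denotes the tautological $1$-form on a cotangent bundle.

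\begin{lem}\label{class}
There is a class $v_\lambda\in H^1(X,\CZ)\otimes\BC$ whose pullback to any smooth projective curve mapping to $\Sigma$ is the de Rham class of $\lambda$.
\end{lem}

\begin{proof}
For $x\in X$, let $\phi_x$ be the primitive of $\lambda$ on $\Sigma$, defined over a small neighborhood of $x$, which vanishes at all points above $x$. Lemma \ref{primitive} also applies to the tautological $\ft$-valued form on $\widetilde X$. By uniqueness, its primitive vanishing above $x$ is $y\mapsto(\phi_x(y_1),\dots,\phi_x(y_n))$. So this function takes values in $\ft$. The differences $\phi_x-\phi_{x'}$ are therefore locally constant functions satisfying (\ref{admissible}). They form a cocycle with values in $\CZ\otimes\BC$, which up to sign represents the required class.
\end{proof}

Let $\widetilde\Sigma_a$ be the normalization of the reduced spectral curve $\Sigma_a\subset T^*C$. It need not be connected.

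\begin{lem}\label{period}
Every non-empty Zariski open subset of $S$ contains a point $a$ with the following property. If $U\subset H^1(\widetilde\Sigma_a,\BQ)$ is a subspace with $[\lambda]\in U\otimes\BC$, then $\dim U\geq2s$.
\end{lem}

\begin{proof}
Over a smooth dense open subset of $S$, the curves $\widetilde\Sigma_a$ form a smooth projective family. Trivialize its cohomology over a small ball. Then $\varpi(a)=[\lambda]$ is a holomorphic map from this ball to a fixed vector space.

Write the local sheets of $\Sigma_a$ as $\lambda_i(z,a)\,dz$. By Cartan's formula, the derivative of $\varpi$ along $w\in T_aS$ is the class of the holomorphic $1$-form obtained by contracting $d\lambda$ with any local lift of $w$. On the sheets this form is $\partial_w\lambda_i\,dz$. It vanishes only for $w=0$, since the sheets and their multiplicities determine $a$. So $d\varpi$ embeds $T_aS$ into $H^{1,0}(\widetilde\Sigma_a)$.

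There are countably many rational subspaces $U$, and each $\varpi^{-1}(U\otimes\BC)$ is an analytic subset of the ball. Choose $a$ outside those which are proper subsets. If $\varpi(a)\in U\otimes\BC$, then $U\otimes\BC$ contains the whole image of $\varpi$. It then contains both $d\varpi(T_aS)$ and its complex conjugate.
\end{proof}

\subsection{Proof of Theorem \ref{support} (b)}
Let $a$ be as in Lemma \ref{period}, and let $F$ be as in Section \ref{s4.3}. By Lemma \ref{twist}, a sufficiently divisible class $v\in H^1(X,\CZ)$ gives a circle action on $\CT$. Let $\gamma_v\in H_1(\CT)$ be the class of an orbit.

The same regluing applies to the pair $(C,\GL_n)$, for which condition (\ref{admissible}) is empty. So a sufficiently divisible class $\xi\in H^1(\Sigma_a,\BQ)$ gives a circle action on $h^{-1}(B)\subset M$. Pulling back $\eta$ by this action and integrating over the circle gives a class $\alpha_\xi\in H^1(h^{-1}B)$. We first show that the pairing
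\begin{equation}\label{pairing}
(\xi,v)\mapsto\langle r^*\alpha_\xi,\gamma_v\rangle
\end{equation}
has rank at least $2s$.

Take $(P,\theta)\in F$. The pullback of $P(V)$ to $C$ is the direct image of a coherent sheaf $\CE$ on $T^*X\times_XC$, whose support is the curve $\Sigma\times_XC$. Let $\Sigma_i$ be the normalizations of the irreducible components of this curve. Let $m_i>0$ be the generic lengths of $\CE$ along them. The natural finite maps $\nu_i:\Sigma_i\to\widetilde\Sigma_a$ are jointly surjective, and they are compatible with the forms $\lambda$.

The number (\ref{pairing}) is the integral of $\eta$ over a $2$-torus. This torus parameterizes the direct images of the sheaves $\CE\otimes\CL_{t,t'}$, where $\CL_{t,t'}$ is the flat line bundle with monodromy $t^v\,t'^{\,\xi}$. The determinant of cohomology is multiplicative in exact sequences, and sheaves of finite length contribute trivial line bundles on the torus. So we may replace $\CE\otimes K_C^{1/2}$ by the direct image of $\bigoplus_i\mathcal O_{\Sigma_i}^{\oplus m_i}$. Grothendieck--Riemann--Roch then gives
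\[
\langle r^*\alpha_\xi,\gamma_v\rangle=\pm\sum_im_i\int_{\Sigma_i}\xi\cup v=\pm\int_{\widetilde\Sigma_a}\xi\cup\mathrm{tr}(v),\qquad\mathrm{tr}(v):=\sum_im_i\,\nu_{i*}(v|_{\Sigma_i}).
\]
The map $H^1(\Sigma_a)\to H^1(\widetilde\Sigma_a)$ is surjective, so the rank of (\ref{pairing}) is the rank of $\mathrm{tr}$. By Lemma \ref{class}, we have $\mathrm{tr}(v_\lambda)=\mu[\lambda]$, where $\mu$ is multiplication by a positive integer on each connected component of $\widetilde\Sigma_a$. Lemma \ref{period}, applied to the image of $\mu^{-1}\mathrm{tr}$, shows that the rank is at least $2s$.

We can therefore choose classes $v_1,\dots,v_{2s}$ and $\alpha_1,\dots,\alpha_{2s}\in H^1(h^{-1}B)$ with $\langle r^*\alpha_j,\gamma_{v_i}\rangle=\delta_{ij}$. The $v_i$ define an action of $T=(\BC^*)^{2s}$ on $Z\cap\CT$ over $B$. Let $K_F$ be the direct image on $B$ of the intersection complex of $Z\cap\CT$. It is a direct summand of $K|_B$.

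By topological invariance, the pullbacks of the intersection complex under the action and under the projection are canonically isomorphic. This gives a coaction $K_F\to K_F\otimes H^*(T)$. Pairing it with the coordinate circles gives morphisms $\iota_i:K_F\to K_F[-1]$. On the stalk cohomology at $a$, the coaction is coassociative and compatible with cup products. Hence
\begin{equation}\label{clifford}
\iota_i\iota_j+\iota_j\iota_i=0,\qquad\alpha_i\alpha_j+\alpha_j\alpha_i=0,\qquad\iota_i\alpha_j+\alpha_j\iota_i=\delta_{ij}.
\end{equation}

By Section \ref{s4.1}, these operators act on the summand $L_F=\bigoplus_kL_F^k$ of $\bigoplus_kL^k$ which corresponds to $K_F$, and they satisfy the same relations there. The relations (\ref{clifford}) are those of a split Clifford algebra, so
\[
L_F=\wedge^*(\alpha_1,\dots,\alpha_{2s})\otimes\bigcap_i\ker\iota_i .
\]
A nonzero element of degree $k$ in the second factor thus produces a nonzero element of degree $k+2s$. By part (a), this forces $k=-s$. So $L_F$ is generated by $L_F^{-s}$ under cup product. Summing over $F$ completes the proof. \qed

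\section{Proofs of the main results}\label{sec5}

\subsection{Proof of Theorem \ref{main} (b)}\label{s5.1}
Let $\Phi:K_Z\otimes\BQ_\ell\to K_{Z^\sigma}\otimes\BQ_\ell$ be the isomorphism of Theorem \ref{lift}. The support of $K_Z$ is $h(Z)$, so $h(Z)=h(Z^\sigma)$. Moreover, $\Phi$ identifies the perverse cohomology sheaves of the two complexes, together with their summands of any strict support $S$.

Fix $S$, and choose $a\in S$ as in Theorem \ref{support} for both $Z$ and $Z^\sigma$. Write $L^k$ and $L'^k$ for the two families of fibers, tensored with $\BQ_\ell$. We prove by induction on $k$ that $\Phi:L^k\to L'^k$ is motivic.

For $k<-s$ both spaces vanish. For $k=-s$, both are sums of copies of the same Tate motive, because $\dim Z=\dim Z^\sigma$. So every linear map between them is motivic. For the inductive step, Theorem \ref{lift} gives a commutative square
\[
\begin{array}{ccc}
H^1(M_a)\otimes L^k&\longrightarrow&L^{k+1}\\[2pt]
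{\scriptstyle\Phi\otimes\Phi}\big\downarrow&&\big\downarrow{\scriptstyle\Phi}\\[2pt]
H^1(M_a)\otimes L'^k&\longrightarrow&L'^{k+1}.
\end{array}
\]
The horizontal maps are motivic, and they are surjective by Theorem \ref{support} (b). The left map is motivic by Proposition \ref{H1} and induction. Hence the right map is motivic.

A morphism between two summands of strict support $S$ is determined by its value at $a$. By (M2), it follows that $\pH^k(\Phi)$ is $\CG$-invariant. In other words, it is a $\BQ_\ell$-linear combination of morphisms of perverse motives. Invertibility is a Zariski open condition on the finite-dimensional rational space of such morphisms. So one of them is an isomorphism. \qed

\subsection{Proof of Theorem \ref{main} (a)}\label{s5.2}
Put $H=\IH^*(Z,\BQ_\ell)$ and $H'=\IH^*(Z^\sigma,\BQ_\ell)$. Since $\sigma_*$ is induced by $\Phi$, it preserves the perverse filtrations $P$. By Section \ref{s5.1} and (M2), the map $\Gr^P\sigma_*$ is motivic.

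The operator $\eta$ on $H$ raises $P$ by at most two and satisfies hard Lefschetz on $\Gr^PH$. Such an operator determines the first Deligne splitting $s_\eta:\Gr^PH\xrightarrow{\simeq}H$ \cite{D2,dC}. This splitting is defined by linear algebra. It is functorial for isomorphisms of triples $(H,P,\eta)$, and it does not change when $\eta$ is multiplied by a nonzero scalar. Let $\eta'$ be cup product with $\sigma_*\eta$ on $H'$. Then $\sigma_*$ is an isomorphism $(H,P,\eta)\simeq(H',P,\eta')$, so
\[
\sigma_*=s_{\eta'}\circ\Gr^P\sigma_*\circ s_\eta^{-1}.
\]

The group $\CG$ preserves $P$. It acts on $\eta$ through the character of $\BQ(-1)$, and by Proposition \ref{H2} it acts on $\eta'$ in the same way. So it commutes with both $s_\eta$ and $s_{\eta'}$. Therefore $\sigma_*$ is motivic.

Preserving $P$ is a rational linear condition. Thus $\sigma_*$ is a $\BQ_\ell$-linear combination of filtered morphisms of motives. As in Section \ref{s5.1}, a general such morphism is a filtered isomorphism. \qed

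\subsection{Proofs of Corollaries \ref{cor1} and \ref{cor2}}
The arguments of Sections \ref{s5.1} and \ref{s5.2} apply without change to the other two theories of Section \ref{s1.3}. For Hodge modules they give Corollary \ref{cor1} (a).

For $\ell$-adic sheaves, note that $Z$ has finitely many conjugates. The proof uses finitely many Dolbeault varieties, morphisms, points $a$, components of fibers, and divisor classes, and these can be chosen independently of $\sigma$ and $\ell$. Taking for $\mathbf k$ a field of definition of all of them gives (b).

The same argument shows that the perverse cohomology sheaves of $K_Z$ and $K_{Z^\sigma}$ are isomorphic over $\mathbf k$. After spreading out, the two complexes therefore have the same trace functions. If $Z$ is rationally smooth, then so is its Betti conjugate $Z^\sigma$, and both intersection complexes equal $\BQ_\ell[\dim Z]$. The Grothendieck--Lefschetz trace formula now gives (c).

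For Corollary \ref{cor2}, take the split form of $G$ over $\BQ$, with simply connected cover $\widetilde G$. Lift the images of the standard generators of $\pi_1(X)$ to $\widetilde G$. The degree of a representation is the product of the commutators of these lifts, which lies in the finite diagonalizable group $\ker(\widetilde G\to G)$. An automorphism $\sigma$ raises this element to the power given by the cyclotomic character. That character is surjective, so some $\sigma$ takes $d$ to $d'$. We apply Theorem \ref{main} to each irreducible component of degree $d$. \qed

\end{document}
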